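\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Regularization of singular L\'evy noise by Lie brackets\\ in Poisson driven SDE's}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a H\"ormander theorem for stochastic differential equations with jumps in which the L\'evy measure may be purely atomic, the driving process may be singular at all times, and there need be no drift. If the Lie brackets of length at least two span the space, the solution has a density at all times as soon as $r^{-2}\int_{|z|\le r}|z|^2\nu(dz)$ tends to infinity along a positive proportion of the dyadic scales. The density is smooth under uniform hypotheses. The condition on $\nu$ is one logarithm below Kallenberg's, and it follows from any power lower bound on the tail of $\nu$. For analytic fields the bracket condition is necessary. For monotone truncated variances the growth condition is necessary for smoothness. The proof uses commutators of jumps of different sizes and Mann's theorem on sums of sets of integers.
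\end{abstract}

\section{Introduction}

The regularity of the law of a stochastic differential equation with jumps has mostly been obtained by transferring to the solution some regularity already present in the noise. A first family of works differentiates with respect to the size of the jumps (cf \cite{bismut} \cite{bgj} \cite{leandre} and, for a complete H\"ormander theorem with stable noise, \cite{hpz}). The lent particle method of Bouleau and Denis \cite{bd} belongs to it, and only needs $C^1$ Lipschitz coefficients and a L\'evy measure $\nu$ carrying a suitable local Dirichlet form. A second family (cf \cite{picard} \cite{ik}) accepts atoms, but asks that the truncated variance
\[
\Theta(r)=r^{-2}\int_{|z|\le r}|z|^2\,\nu(dz)
\]
be at least $r^{-\alpha}$ at all small scales. For a real L\'evy process, either kind of assumption forces the process itself to have a density. Kallenberg's condition $\Theta(r)/\log(1/r)\to\infty$ already gives a smooth one \cite{kallenberg}, whereas a large tail $\nu(|z|>r)$ does not guarantee any density \cite{orey}.

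One way to regularize a singular noise is known. Nourdin and Simon \cite{ns} and Kulik \cite{kulik} showed that a non-degenerate drift converts the randomness of the jump times into a density, and Kulik obtained smooth densities in this way for additive noise. When there is no drift and $\nu$ is atomic, nothing is left to differentiate. Bouleau and Denis conclude \cite{bd} with the opinion that Malliavin calculus alone will not account for all the regularizing effects of L\'evy processes.

We show here that the non-commutativity of the jumps is by itself such an effect. It is easily seen on the generalized Ornstein-Uhlenbeck process
\begin{equation}\label{gou}
X_t=e^{Z^1_t}\Big(x+\int_0^te^{-Z^1_{u-}}\,dZ^2_u\Big),
\end{equation}
where $Z^1,Z^2$ are independent driftless subordinators with L\'evy measure $\sum_{s\ge1}m_s\delta_{2^{-s}}$. The jumps act by dilations $x\mapsto e^ax$ and translations $x\mapsto x+b$.
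\begin{enumerate}
\item A function of period $2^{-S}$ is invariant under all the translations of size $2^{-s}$, $s\le S$. So these jumps, however numerous, do not help to smooth $Z^2$ at frequency $2^S$.
\item The commutator of a dilation and a translation is the translation by $b(1-e^{-a})\approx ab$. If $ab$ is a small fixed multiple of $2^{-S}$, it moves every function of frequency $2^S$ by a fixed proportion of its $L^2$ norm. Hence so does one of the two jumps.
\item There are about $S$ such pairs $(a,b)$. If $m_s\ge\lambda$, the frequency $2^S$ should therefore be damped like $2^{-c\lambda tS}$, which is a gain of $c\lambda t$ derivatives.
\end{enumerate}
With longer commutators, a positive proportion of the scales $s$ is enough. Theorem \ref{local} below gives the following.

{\it If $m_s\to\infty$, however slowly, along a set of integers of positive lower density, then $X_t$ has a density for every $t>0$.}

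\noindent Yet $Z^1_t$ and $Z^2_t$ may then be carried by sets of arbitrarily small Hausdorff dimension (Section 3.4).

The purpose of this article is to establish this for general equations in $\R^d$. H\"ormander's condition is replaced by the requirement that the brackets {\it of length at least two} span the space. We obtain smooth densities under uniform hypotheses (Theorem \ref{smooth}), and densities under a hypothesis at the starting point (Theorem \ref{local}). The statements are in Section 2.3, and the proofs fill the rest of Section 2.

Several ingredients have a history. The estimation of a commutator of flows in $L^2$ goes back to H\"ormander \cite{hormander}. The use of commutators to reach small scales is the Solovay-Kitaev idea, applied to spectral gaps by Dolgopyat \cite{dolgopyat}. The general principle that non-commutativity removes arithmetic obstructions is familiar for random walks on compact groups (cf \cite{bg} \cite{varju}). Logarithmic coercivity combined with a time dependent Sobolev exponent is used for the Boltzmann equation in \cite{muxy}.

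Section 3 treats L\'evy measures known only through their tail (Section 3.1), gives a necessary and sufficient condition when $\Theta$ is monotone (Section 3.2), and considers a single scalar noise (Section 3.3). It ends with the necessity of the bracket condition (Section 3.4) and of some spreading of the jumps over the scales (Section 3.5).

\section{Hypotheses, results and proofs.}

\subsection{The equation.}

Let $0<r_0\le1$ and let $\nu$ be a measure on $\{z\in\R^m:0<|z|\le r_0\}$ with $\int|z|^2\nu(dz)<\infty$. Let $\tilde N$ be a compensated Poisson measure with intensity $dt\,\nu(dz)$. We study
\begin{equation}\label{eq}
X_t=x+\int_0^tb(X_u)\,du+\int_0^t\!\!\int c(X_{u-},z)\,\tilde N(du,dz),\qquad x\in\R^d .
\end{equation}
We put $\varphi_z(x)=x+c(x,z)$ and $P_tf(x)=\E f(X_t)$. The generator is
\[
Lf=b\cdot\nabla f+\int\big(f\circ\varphi_z-f-c(\cdot,z)\cdot\nabla f\big)\,\nu(dz).
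\]

\noindent\underline{Hypothesis (R)}. The maps $b$ and $c$ are $C^\infty$ on $\R^d$ and $\R^d\times\{|z|\le r_0\}$, $c(\cdot,0)=0$, $\det D\varphi_z(x)$ never vanishes, and the solutions of (\ref{eq}) do not explode.

\medskip
\noindent\underline{Hypothesis (R$_u$)}. Hypothesis (R) holds, $b$ and $c$ are bounded with all their derivatives, and $\det D\varphi_z(x)$ is bounded away from $0$.

\medskip
Under (R$_u$) the $\varphi_z$ are diffeomorphisms of $\R^d$, and the derivatives of $\varphi_z^{\pm1}$ are bounded uniformly in $z$. We write $|\cdot|_\ell$ for the norm of $C_b^\ell$, $\|\cdot\|$ for the $L^2$ norm, $\Lambda=(1-\Delta_x)^{1/2}$, and $\|f\|_\sigma=\|\Lambda^\sigma f\|$ for the norm of the Sobolev space $H^\sigma$. Functions are real valued and $\cS$ is the Schwartz space.

\subsection{Admissible vector fields and their brackets.}

The lower density of a set $A$ of positive integers is $\liminf_{y\to\infty}|A\cap[1,y]|/y$. For a unit vector $e\in\R^m$ and $\eps>0$, let $C(e,\eps)$ be the set of $z\neq0$ such that $z/|z|$ is within $\eps$ of $e$ or of $-e$, and
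\[
\Theta_{e,\eps}(r)=r^{-2}\int_{C(e,\eps)\cap\{|z|\le r\}}|z|^2\,\nu(dz).
\]
We say that $\nu$ has {\it index zero} if $\int|z|^\gamma\nu(dz)<\infty$ for every $\gamma>0$. In that case $b_0=b-\int c(\cdot,z)\nu(dz)$ is the drift of the uncompensated equation.

Let $\delta\in(0,1]$ and $\lambda>0$. A vector field $V$ is called {\it $(\delta,\lambda)$-admissible} in each of the following cases.
\begin{itemize}
\item[(a)] $V=D_zc(\cdot,0)e$ and, for every $\eps>0$, the set $\{s:\Theta_{e,\eps}(2^{-s})\ge\lambda\}$ has lower density at least $\delta$.
\item[(b)] $\nu$ has index zero and $V=b_0$.
\item[(c)] $V=D^2W(W,W)$, where $c(x,ae)=aW(x)$ for all real $|a|\le r_0$, and the set of $s$ such that $\nu(\{ae:2^{-s-1}<|a|\le2^{-s}\})\ge\lambda$ has lower density at least $\delta$.
\end{itemize}
It is called {\it admissible} if, for some $\delta$, it is $(\delta,\lambda)$-admissible for every $\lambda$. The main case is (a). Case (b) lets the drift take part in the brackets, and case (c) serves for It\^o equations with a single noise.

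Given $V_1,\dots,V_p$, the brackets of length one are the $V_i$. If $V$ and $W$ are brackets of lengths $k$ and $k'$, then $[V,W]=DW\,V-DV\,W$ is a bracket of length $k+k'$. A finite family $\cF$ of fields {\it spans uniformly} if $\sum_{W\in\cF}\langle W(x),\xi\rangle^2\ge c_1|\xi|^2$ for some $c_1>0$ and all $x,\xi\in\R^d$.

\medskip
\noindent\underline{Hypothesis (B)}. The brackets of length at least two of $V_1,\dots,V_p$ span $\R^d$ at the starting point $x$.

\medskip
\noindent\underline{Hypothesis (B$_u$)}. A finite family of brackets of length at least two of $V_1,\dots,V_p$ spans uniformly.

\subsection{Main results.}

\begin{Th}\label{smooth}
Assume {\rm(R$_u$)}, and let $V_1,\dots,V_p$ be $(\delta,\lambda)$-admissible fields satisfying {\rm(B$_u$)}. There is $\kappa>0$, depending only on $\delta$ and $V_1,\dots,V_p$, such that for all $\sigma\in\R$ and $t>0$
\begin{equation}\label{gain}
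\|P_tf\|_{\sigma+\kappa\lambda t}\le C_{\sigma,t}\|f\|_\sigma,\qquad f\in\cS .
\end{equation}
If $\kappa\lambda t>2k+d$, then $X_t$ has a density $p_t(x,y)$ which belongs to $C^k_b(\R^d\times\R^d)$. In particular, if the fields are admissible, then $p_t\in C_b^\infty(\R^d\times\R^d)$ for every $t>0$.
\end{Th}

\begin{Th}\label{local}
Assume {\rm(R)}, and let $V_1,\dots,V_p$ be admissible fields satisfying {\rm(B)}. Then $X_t$ has a density for every $t>0$.
\end{Th}

\noindent{\it Remark} 1. Suppose that the noise consists of independent real L\'evy processes $Z^1,\dots,Z^m$, with L\'evy measures $\nu_i$ and truncated variances $\Theta_i$, so that $\nu$ is carried by the axes. Suppose that $c(x,z)=\sum z_iV_i(x)$ (It\^o form) or $\varphi_z=\exp(\sum z_iV_i)$ (canonical form). Then $V_i$ is admissible as soon as
\begin{equation}\label{A}
\Theta_i(2^{-s})\to\infty\quad\mbox{along a set of integers $s$ of positive lower density.}
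\end{equation}
This set may depend on $i$. No symmetry of $\nu_i$ and no arithmetic property of the jump sizes is required.

\subsection{Long brackets and sums of scales.}

The first lemma explains the part played by length two: it gives brackets of arbitrarily large length.

\begin{Le}\label{long}
Let $V_1,\dots,V_p\in C_b^\infty$ satisfy {\rm(B$_u$)}. For every $n\ge2$, a finite family $\cF_n$ of brackets of length at least $n$ spans uniformly.
\end{Le}
\begin{proof}
A finite family spans uniformly if and only if, at each $x$, every unit vector is a linear combination of its values with coefficients bounded independently of $x$. The family $\cF_2$ is given. Suppose $\cF_n$ constructed, and fix $x$ and a member $[V,W]$ of $\cF_2$. There are combinations $V',W'$ of members of $\cF_n$, with bounded constant coefficients, such that $V'(x)=V(x)$ and $W'(x)=W(x)$. The fields $V-V'$ and $W-W'$ vanish at $x$, hence so does their bracket. Therefore
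\[
[V,W](x)=[V',W](x)+[V,W'](x)-[V',W'](x).
\]
The right side is a bounded combination of the values at $x$ of brackets of length at least $n+1$, taken from a finite family which does not depend on $x$. This family is $\cF_{n+1}$.
\end{proof}

The size of a commutator is the product of the sizes of its entries, so we shall have to write a given scale as a sum of available ones. The Schnirelmann density of a set $B$ of non-negative integers is $\mathrm{ds}(B)=\inf_{y\ge1}|B\cap[1,y]|/y$, where $y$ runs over the integers. Mann's theorem \cite{mann} states that $\mathrm{ds}(B+B')\ge\min(1,\mathrm{ds}(B)+\mathrm{ds}(B'))$ when $B$ and $B'$ contain $0$.

\begin{Le}\label{sums}
Let $\delta\in(0,1]$, and let $k\ge2/\delta$, $y_0\ge1$ and $M\ge ky_0$ be integers. Let $A_1,\dots,A_k$ be sets of positive integers with $|A_j\cap[1,y]|\ge\delta y$ for all integers $y\in[y_0,M]$. Then there are $s_j\in A_j$ with $M\le s_1+\dots+s_k\le M+k$.
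\end{Le}
\begin{proof}
Let $a_j$ minimize $|A_j\cap[1,y]|-\delta y/2$ over the integers $y\in[0,M]$. This function vanishes at $0$ and is positive on $[y_0,M]$, so $a_j<y_0$. By minimality, $|A_j\cap(a_j,a_j+y]|\ge\delta y/2$ for $1\le y\le M-a_j$. In particular $a_j+1\in A_j$. The set
\[
B_j=\{0\}\cup\{y\ge1:\ a_j+y\in A_j\ \mbox{ or }\ y>M-a_j\}
\]
has Schnirelmann density at least $\delta/2$. By Mann's theorem, $M-\sum a_j=\sum y_j$ with $y_j\in B_j$, and necessarily $y_j\le M-a_j$. We take $s_j=a_j+\max(y_j,1)$.
\end{proof}

\subsection{Commutators.}

In order to include the drift we work with functions $U\in\cS(\R\times\R^d)$ of time and space. A pair $g=(\tau,\phi)$, where $\tau\in\R$ and $\phi$ is a diffeomorphism of $\R^d$, acts by $g(t,x)=(t+\tau,\phi(x))$. We identify $\phi$ with $(0,\phi)$. For fixed $U$ we set
\[
\rho(g)=\|U\circ g-U\| .
\]
If $g$ and $g'$ have Jacobians in $[1/2,2]$, then $\rho(g^{-1})\le\sqrt2\,\rho(g)$ and $\rho(gg')\le\sqrt2\,\rho(g)+\rho(g')$, the second inequality using only the Jacobian of $g'$. Hence a word $w$ of bounded length in such maps $g_j$ and their inverses satisfies
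\begin{equation}\label{word}
\rho(w)\le C\max_j\rho(g_j).
\end{equation}
We call $g=(\tau,\phi)$ a {\it $(V,s)$-move of accuracy $(\eps,\ell)$} if there is a real $\zeta$ such that
\[
2^{-s-5}\le|\zeta|\le\min(2^{-s},\eps),\qquad|\phi-\id-\zeta V|_\ell\le\eps|\zeta| .
\]

\begin{Pro}\label{gap}
Let $V_1,\dots,V_p\in C_b^\infty$ satisfy {\rm(B$_u$)}, and let $\delta\in(0,1]$. There are $\eps,\eta,c_0\in(0,1)$ and integers $\ell,S_0$ with the following property. Let $S\ge S_0$ be an integer, and let the Fourier transform of $U$ in $x$ be supported in $\{2^{S-1}\le|\xi|\le2^{S+1}\}$. Suppose that for each $i$ we are given a set $A_i$ with
\[
|A_i\cap[1,y]|\ge\delta y\quad\mbox{for all integers }y\in[\eta S,2S],
\]
and for each $s\in A_i$ a $(V_i,s)$-move $g_{i,s}$ of accuracy $(\eps,\ell)$. Then $\rho(g_{i,s})\ge c_0\|U\|$ for some $i$ and $s$.
\end{Pro}
\begin{proof}
Let $n=\lceil2/\delta\rceil$, let $\cF_n$ be given by Lemma \ref{long}, and let $n'$ be the largest length of its members. We take $\ell=2n'$ and $\eta=1/(2n')$. The constants $C$ below do not depend on $\eps$, which will be chosen small.

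1. {\it One commutator.} Let $\phi=\id+a$ and $\phi'=\id+a'$, with $\alpha=|a|_{j+2}$ and $\alpha'=|a'|_{j+2}$ small. By Taylor's formula,
\[
R:=\phi\phi'-\phi'\phi=(a\circ\phi'-a)-(a'\circ\phi-a')=-[a,a']+O\big(\alpha\alpha'(\alpha+\alpha')\big)
\]
in $C_b^j$. With $\Psi=(\phi'\phi)^{-1}$ we have $|D\Psi-I|_j\le C(\alpha+\alpha')$ and
\begin{equation}\label{comm0}
\Psi\phi\phi'-\id=\Big(\int_0^1D\Psi(\phi'\phi+vR)\,dv\Big)R .
\end{equation}
So the commutator $\Psi\phi\phi'$ satisfies
\begin{equation}\label{comm}
\big|\Psi\phi\phi'-\id+[a,a']\big|_j\le C\alpha\alpha'(\alpha+\alpha').
\end{equation}

2. {\it Iteration.} Let $W$ be a bracket of length $k\le n'$ with entries $V_{i_1},\dots,V_{i_k}$. Replace each entry by a move for this field, with parameter $\zeta_j$, and each Lie bracket by a group commutator. We get a word $w$ of bounded length, whose time component is zero if $k\ge2$. By induction on $k$, (\ref{comm}) shows that its space component $\id+a$ satisfies
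\begin{equation}\label{iter}
|a-\zeta W|_{\ell-2k+2}\le C\eps|\zeta|,\qquad\zeta=\pm\zeta_1\cdots\zeta_k .
\end{equation}

3. {\it Choice of the bracket and of the scales.} As $\cF_n$ spans uniformly and $\|\nabla U\|\ge2^{S-1}\|U\|$, some $W\in\cF_n$ satisfies $\|W\cdot\nabla U\|\ge c_22^S\|U\|$, where $c_2>0$ depends only on $\cF_n$. Let $k\in[n,n']$ be its length, and let $q\ge1$ be an integer to be fixed. For $S\ge\max(q,2n')$, Lemma \ref{sums} applies with $y_0=\lceil\eta S\rceil$ and $M=S+q$. It gives $s_j\in A_{i_j}$ with $S+q\le\sum s_j\le S+q+k$. We form $w$ with the moves $g_{i_j,s_j}$. Then
\[
\theta:=2^S|\zeta|\in[2^{-q-6n'},2^{-q}].
\]
The maps $\id+va$, $0\le v\le1$, are diffeomorphisms with Jacobian at least $1/2$. Taylor's formula therefore gives
\[
\|U\circ w-U-a\cdot\nabla U\|\le C|a|_0^2\,\|D_x^2U\|\le C\theta^2\|U\| .
\]
Together with (\ref{iter}) this yields $\rho(w)\ge(c_2-C\eps-C\theta)\,\theta\,\|U\|$. We fix $\eps$ small and $q$ large, so that the first factor is at least $c_2/2$, and we conclude by (\ref{word}).
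\end{proof}

\subsection{Moves produced by the jumps.}

Until the end of the proof of Theorem \ref{smooth} we assume (R$_u$). For a function of $x$, or of $(t,x)$, we put
\[
\cD(U)=\int\|U\circ\varphi_z-U\|^2\,\nu(dz).
\]
We set $Y=\partial_t-b_0\cdot\nabla$ if $\nu$ has index zero, and $Y=0$ otherwise. Given $\eta\in(0,1)$, let
\[
\gamma=\eta/8,\qquad Q_S(U)=\cD(U)+2^{-2\gamma S}\|YU\|^2 .
\]

\begin{Le}\label{moves}
Let $V$ be $(\delta,\lambda)$-admissible, let $\eps,\eta\in(0,1)$ and $\ell\ge1$. For all large $S$ and every $U\in\cS(\R\times\R^d)$ there is a set $A$ with $|A\cap[1,y]|\ge\delta y/4$ for all integers $y\in[\eta S,2S]$, and for each $s\in A$ a $(V,s)$-move $g_s$ of accuracy $(\eps,\ell)$, such that
\[
\rho(g_s)^2\le\frac{K}{\lambda S}\,Q_S(U).
\]
The constant $K$ depends only on $\delta$ and $\eta$, and the threshold for $S$ does not depend on $U$.
\end{Le}
\begin{proof}
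{\it Case} (a). Let $z\in C(e,\eps')$ with $|z|\le2^{-s}$, and let $k=\lfloor2^{-s}/|z|\rfloor$. The iterates $\varphi_z^j=\id+a_j$ satisfy $a_{j+1}=a_j+c(\id+a_j,z)$, and $|c(\cdot,z)|_{\ell+1}\le C|z|$. By induction, for $s\ge s_0$ large and $j\le k$, we have $|a_j|_\ell\le Cj|z|\le1$. It follows that
\[
|a_k-kD_zc(\cdot,0)z|_\ell\le C(k|z|)^2 .
\]
We fix $\eps'$ small and $s_0$ large. Then $\varphi_z^k$ is a $(V,s)$-move of the required accuracy, with $\zeta=\pm k|z|$, and the $\varphi_z^j$ have Jacobians at least $1/2$. By telescoping,
\begin{equation}\label{power}
\rho(\varphi_z^k)^2\le2k^2\rho(\varphi_z)^2\le2\cdot4^{-s}|z|^{-2}\rho(\varphi_z)^2 .
\end{equation}

We now share the jumps among the scales. Let $\mu$ be the restriction of $|z|^2\nu(dz)$ to $C(e,\eps')$, and let $A^0$ be the set of $s\in[s_0,2S]$ such that $\mu(|z|\le2^{-s})\ge\lambda4^{-s}$. There are measures $\mu_s$, $s\in A^0$, carried by $\{|z|\le2^{-s}\}$, of mass $\lambda4^{-s}/2$, and with $\sum\mu_s\le\mu$. They are constructed from the largest $s$ downwards: when $s$ is reached, the mass already used is at most $\lambda4^{-s}/6$.

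Choose $z_s\in C(e,\eps')$, $|z_s|\le2^{-s}$, at which $|z|^{-2}\rho(\varphi_z)^2$ does not exceed its $\mu_s$-average, and let $g_s$ be the corresponding power of $\varphi_{z_s}$. By (\ref{power}),
\[
\sum_{s\in A^0}\rho(g_s)^2\le\frac4\lambda\sum_{s\in A^0}\int|z|^{-2}\rho(\varphi_z)^2\,\mu_s(dz)\le\frac4\lambda\,\cD(U).
\]
Thus at most $\delta\eta S/8$ indices satisfy $\rho(g_s)^2>32\,\cD(U)/(\delta\eta\lambda S)$. We remove them from $A^0$ to get $A$. For large $S$ and $y\in[\eta S,2S]$ we have $|A^0\cap[1,y]|\ge3\delta y/4$, hence $|A\cap[1,y]|\ge\delta y/2$.

{\it Case} (b). We take $A=\{s\ge2\gamma S\}$ and $g_s=(2^{-s},\exp(-2^{-s}b_0))$, which is the flow of $Y$ at time $2^{-s}$. For large $S$ these are moves of the required accuracy, $|A\cap[1,y]|\ge y/2$ for $y\ge\eta S$, and
\[
\rho(g_s)^2\le2\cdot4^{-s}\|YU\|^2\le2^{1-2\gamma S}Q_S(U)\le Q_S(U)/(\lambda S).
\]

{\it Case} (c). Write $\phi_a=\id+aW$. For each $s\in[s_0,2S]$ in the set which appears in (c), choose $a_s$ with $2^{-s-1}<|a_s|\le2^{-s}$ such that $\rho(\phi_{a_s})^2$ does not exceed its $\nu$-average over these sizes. Then $\sum_s\rho(\phi_{a_s})^2\le\cD(U)/\lambda$. Removing indices as in case (a), we get a set $A'$ with $|A'\cap[1,y]|\ge\delta y/2$ on $[\eta S/10,2S]$, on which $\rho(\phi_{a_s})^2\le K'\cD(U)/(\lambda S)$, with $K'=K'(\delta,\eta)$.

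With $G(a)=\int_0^1DW(\id+vaW)\,W\,dv$ we have, in $C_b^\ell$,
\[
\phi_a\phi_{a'}-\phi_{a'}\phi_a=aa'\big(G(a')-G(a)\big)=\tfrac12aa'(a'-a)\big(V+O(|a|+|a'|)\big).
\]
Let $s_1=\min A'\le\eta S/10+1$ and let $s\in A'$, $s\ge s_1+2$. Then $|a_s|\le|a_{s_1}|/2$. By (\ref{comm0}), the commutator of $\phi_{a_{s_1}}$ and $\phi_{a_s}$ is a $(V,2s_1+s)$-move, of the required accuracy if $s_0$ is large. Its $\rho$ is controlled by (\ref{word}). Let $A$ be the set of these integers $2s_1+s$. For large $S$ and $y\in[\eta S,2S]$ we have $y-2s_1\ge3y/4$, so $|A\cap[1,y]|\ge3\delta y/8-2\ge\delta y/4$.
\end{proof}

\subsection{Energy estimates.}

We use the standard calculus of the symbol classes $S^\sigma_{1,0}$ (cf \cite{hormander3} \S18.1). An operator of order $\sigma$ maps $H^{\sigma'+\sigma}$ into $H^{\sigma'}$, and its commutator with a vector field in $C_b^\infty$ is again of order $\sigma$. The bounds involve finitely many seminorms. We also recall that the operators $T_zf=f\circ\varphi_z$ and their inverses are bounded on $H^\sigma$, uniformly in $z$ and locally uniformly in $\sigma$.

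\begin{Le}\label{energy}
The following estimates hold for $f\in\cS(\R^d)$, locally uniformly in $\sigma\in\R$.
\begin{enumerate}
\item[(i)] $\|[B,T_z]f\|\le C|z|\,\|f\|_\sigma$ for Fourier multipliers $B$ whose symbols are bounded in $S^\sigma_{1,0}$.
\item[(ii)] $2\langle Lf,f\rangle_\sigma\le-\frac12\cD(\Lambda^\sigma f)+C\|f\|_\sigma^2$.
\item[(iii)] If $\nu$ has index zero and $0<\gamma\le1$, then $\|Lf-b_0\cdot\nabla f\|_{\sigma-\gamma}\le C\|f\|_\sigma$.
\end{enumerate}
\end{Le}
\begin{proof}
Fix $z$ and, for $v\in[0,1]$, let $f_v=T_{vz}f$. Then $\partial_vf_v=W_vf_v$, where the field $W_v=(D\varphi_{vz})^{-1}\partial_v\varphi_{vz}$ acts as a derivation. For every $j$ we have $|W_v|_j\le C_j|z|$ and $|\partial_vW_v|_j\le C_j|z|^2$. Assertion (i) follows from
\[
[B,T_z]=T_z\int_0^1T_{vz}^{-1}[B,W_v]T_{vz}\,dv .
\]
We also have $\|T_zf-f\|_{\sigma-1}\le C|z|\,\|f\|_\sigma$. By interpolation $\|T_zf-f\|_{\sigma-\gamma}\le C|z|^\gamma\|f\|_\sigma$, which gives (iii).

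For a field $W$ and an operator $B$ of order $2\sigma$, the operator
\[
\partial_WB:=BW+W^*B=[B,W]-(\mathrm{div}\,W)B
\]
has order $2\sigma$. The function $F(v)=\|f_v\|_\sigma^2$ satisfies $F'(v)=\langle(\partial_{W_v}\Lambda^{2\sigma})f_v,f_v\rangle$ and
\[
F''(v)=\big\langle(\partial_{\partial_vW_v}\Lambda^{2\sigma}+\partial_{W_v}\partial_{W_v}\Lambda^{2\sigma})f_v,f_v\big\rangle=O(|z|^2\|f\|_\sigma^2).
\]
Consequently, using (i) with $B=\Lambda^\sigma$,
\begin{align*}
2\langle T_zf-f-W_0f,f\rangle_\sigma&=F(1)-F(0)-F'(0)-\|T_zf-f\|_\sigma^2\\
&\le-\tfrac12\|T_z\Lambda^\sigma f-\Lambda^\sigma f\|^2+C|z|^2\|f\|_\sigma^2 .
\end{align*}
Here $W_0=D_zc(\cdot,0)z$ differs from $c(\cdot,z)$ by $O(|z|^2)$ in every $C_b^j$. So $Lf=\tilde b\cdot\nabla f+\int(T_zf-f-W_0f)\,\nu(dz)$ with $\tilde b\in C_b^\infty$. Since $2\langle\tilde b\cdot\nabla f,f\rangle_\sigma=\langle(\partial_{\tilde b}\Lambda^{2\sigma})f,f\rangle\le C\|f\|_\sigma^2$, we get (ii).
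\end{proof}

\begin{Pro}\label{coercive}
Under the hypotheses of Theorem \ref{smooth} there are $\gamma\in(0,1)$ and $\kappa_0>0$, depending only on $\delta$ and $V_1,\dots,V_p$, such that for all $U\in\cS(\R\times\R^d)$
\[
\kappa_0\lambda\,\|(\log\Lambda)^{1/2}U\|^2\le\cD(U)+\|\Lambda^{-\gamma}YU\|^2+C\|U\|^2 .
\]
\end{Pro}
\begin{proof}
We take $\eps,\eta,c_0,\ell$ from Proposition \ref{gap} applied with $\delta/4$, and $\gamma=\eta/8$. Let $\chi_S$, $S\ge0$, be smooth dyadic Fourier multipliers in $x$ with $\sum\chi_S^2=1$, the symbol of $\chi_S$ being supported in $\{2^{S-1}\le|\xi|\le2^{S+1}\}$ for $S\ge1$. Proposition \ref{gap} and Lemma \ref{moves}, applied to $\chi_SU$, give
\begin{equation}\label{block}
c_0^2K^{-1}\lambda S\,\|\chi_SU\|^2\le Q_S(\chi_SU)
\end{equation}
for all $S$ beyond a threshold independent of $U$.

The finite sums $\sum\pm\chi_S$ are bounded in $S^0_{1,0}$. Averaging Lemma \ref{energy}(i) over the signs, we get $\sum_S\|[\chi_S,T_z]U\|^2\le C|z|^2\|U\|^2$. Hence
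\[
\sum_S\cD(\chi_SU)\le2\cD(U)+C\|U\|^2 .
\]
The commutators $[\chi_S,Y]$ are uniformly bounded on $L^2$, so
\[
\sum_S2^{-2\gamma S}\|Y\chi_SU\|^2\le4\|\Lambda^{-\gamma}YU\|^2+C\|U\|^2 .
\]
It remains to sum (\ref{block}) over $S$, and to note that $\log\Lambda\le S+2$ on the support of $\chi_S$.
\end{proof}

\subsection{Obtaining the densities.}

\begin{proof}[Proof of Theorem \ref{smooth}]
Under (R$_u$) the solution is smooth in $x$, and $X_t-x$ and its derivatives in $x$ have moments of all orders, bounded uniformly in $x$ and locally uniformly in $t$ (cf \cite{kunita} Chap.~3 and 4). Hence $P_t$ preserves $\cS$, and for $f\in\cS$ the function $u_t=P_tf$ is smooth in $t$ with values in $\cS$ and solves $\partial_tu=Lu$. Lemma \ref{energy}(ii) first gives
\begin{equation}\label{bounded}
\|P_tf\|_\sigma\le e^{C_\sigma t}\|f\|_\sigma .
\end{equation}

Fix $T>0$ and $\sigma_0\in\R$. Put $H=\kappa_0\lambda/8$ and $\sigma_1=\sigma_0+HT/8$. Choose a smooth function $\sigma(t)$ with values in $[\sigma_0,\sigma_1]$, equal to $\sigma_0$ outside $[T/8,7T/8]$, equal to $\sigma_1$ on $[3T/8,5T/8]$, and with $|\sigma'|\le H$. Choose $\psi\in C_c^\infty((0,T))$ equal to $1$ on $[T/8,7T/8]$, and set
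\[
U_t=\psi(t)\,\Lambda^{\sigma(t)}u_t .
\]
The derivative of $t\mapsto\|U_t\|^2$ has integral zero, and $\sigma(t)=\sigma_0$ wherever $\psi'\ne0$. By Lemma \ref{energy}(ii) and (\ref{bounded}) we obtain
\[
\cD(U)\le4H\|(\log\Lambda)^{1/2}U\|^2+C\|U\|^2+C\|f\|_{\sigma_0}^2 .
\]
When $\nu$ has index zero,
\[
YU=\psi'\Lambda^{\sigma_0}u+\sigma'(\log\Lambda)U+\psi\Lambda^\sigma(Lu-b_0\cdot\nabla u)+\psi[\Lambda^\sigma,b_0\cdot\nabla]u ,
\]
so $\|\Lambda^{-\gamma}YU\|\le C\|U\|+C\|f\|_{\sigma_0}$ by Lemma \ref{energy}(iii). Otherwise $YU=0$. As $4H=\kappa_0\lambda/2$, Proposition \ref{coercive} yields
\[
\|(\log\Lambda)^{1/2}U\|^2\le C\|U\|^2+C\|f\|_{\sigma_0}^2 .
\]
On the other hand, separating the frequencies where $\Lambda>R$ from the others,
\[
\|U\|^2\le(\log R)^{-1}\|(\log\Lambda)^{1/2}U\|^2+CR^{2(\sigma_1-\sigma_0)}\|f\|_{\sigma_0}^2 .
\]
For $R$ large these two inequalities give $\|U\|\le C\|f\|_{\sigma_0}$. Thus $\|u_t\|_{\sigma_1}\le C\|f\|_{\sigma_0}$ for some $t\in[3T/8,5T/8]$, and then for $t=T$ by (\ref{bounded}). This is (\ref{gain}) with $\kappa=\kappa_0/64$.

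Let finally $\sigma=\kappa\lambda t/2>k+d/2$. The operator $P_t$ extends continuously from $H^{-\sigma}$ to $H^\sigma$, and the Dirac mass $\delta_x$ is a $C_b^k$ function of $x$ with values in $H^{-\sigma}$. So $p_t(x,y)=\langle\delta_x,P_t\delta_y\rangle$ belongs to $C^k_b$, and $P_tf(x)=\int p_t(x,y)f(y)\,dy$ for $f\in\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\beta\in C_c^\infty(\R^d)$ be equal to $1$ on a large ball, and let $r_1\le r_0$. The {\it truncated equation} uses only the marks $|z|\le r_1$, and has coefficients $\beta c$ and $\beta\,(b-\int_{|z|>r_1}c(\cdot,z)\nu(dz))$. It satisfies (R$_u$) if $r_1$ is small.

1. {\it Absolute continuity is preserved.} Estimate (\ref{bounded}) uses only (R$_u$). With $\sigma=0$ it shows, by duality, that the truncated equation sends measures with $L^2$ densities to measures with $L^2$ densities. By monotone approximation it preserves absolute continuity. So does each $\varphi_z$, being a local diffeomorphism.

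Until it leaves the ball, $X$ is obtained by interlacing the truncated equation with the finitely many jumps whose marks exceed $r_1$. Let $X_0$ be absolutely continuous and $E$ a Lebesgue null Borel set. Conditioning on these jumps, we see that $\bbP(X_t\in E)$ is at most the probability of leaving the ball by time $t$. The ball is arbitrary, so $\bbP(X_t\in E)=0$. Hence $\{y:P_t(y,E)>0\}$ is a null set.

2. {\it Small times.} Choose $\varrho>0$ such that finitely many brackets of length at least two span $\R^d$ at all points of $\{|y-x|\le3\varrho\}$, and take $\beta=1$ near this ball. Let $\omega$ be smooth, equal to $0$ for $|y-x|\le\varrho$ and to $1$ for $|y-x|\ge2\varrho$. We add to the truncated equation, in It\^o form, $3d$ independent noises acting through the fields
\[
\omega\,\partial_j,\qquad\omega\sin y_j\,\partial_j,\qquad\omega\cos y_j\,\partial_j\qquad(1\le j\le d).
\]
Each has L\'evy measure $\sum_{2^{-s}\le r_1}s\,(\delta_{2^{-s}}+\delta_{-2^{-s}})$, which is symmetric and has index zero. For small $r_1$ the new equation satisfies (R$_u$). The added fields are admissible, and so are the truncated versions of the $V_i$, which coincide with the $V_i$ near $\{|y-x|\le3\varrho\}$. For $|y-x|>2\varrho$, the brackets of the added fields include $\cos y_j\,\partial_j$ and $-\sin y_j\,\partial_j$. So (B$_u$) holds, and by Theorem \ref{smooth} the solution $X'$ of the new equation has densities at all positive times.

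The processes $X$ and $X'$ started at $x$ coincide on a random interval $[0,\tau)$ with $\tau>0$ a.s. If $E$ is null and $0<v<t$, then $E'=\{y:P_{t-v}(y,E)>0\}$ is null by the first part. Therefore
\[
\bbP(X_t\in E)\le\bbP(X_v\in E')\le\bbP(\tau\le v),
\]
and we let $v\to0$.
\end{proof}

\section{Applications and optimality.}

Except in Proposition \ref{count}, the noise consists of independent real L\'evy processes, as in Remark 1.

\subsection{L\'evy measures with a power tail.}

Under the bracket condition, the order condition $\Theta(r)\ge r^{-\alpha}$ can be replaced by a mere count of the jumps, however lacunary their sizes.

\begin{Cor}
Suppose that $\nu_i(|z|>r)\ge r^{-\alpha}$ for some $\alpha>0$, all $i$ and all small $r$. Then $X_t$ has a density for all $t>0$ under {\rm(R)} and {\rm(B)}, and a $C_b^\infty$ density under {\rm(R$_u$)} and {\rm(B$_u$)}.
\end{Cor}
\begin{proof}
Let $m_j=\nu_i(2^{-j-1}<|z|\le2^{-j})$, so that $m_j\le C4^j$. For large $y$ there is $j<y$ with $m_j\ge2^{\alpha y}/y$, and then $j>\alpha y/3+1$. For $j-\alpha y/3\le s\le j$ we have
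\[
\Theta_i(2^{-s})\ge4^{s-j-1}m_j\ge2^{\alpha y/3}/(4y).
\]
So for every $\lambda$ the set $\{s:\Theta_i(2^{-s})\ge\lambda\}$ has lower density at least $\alpha/3$, and $V_i$ is admissible.
\end{proof}

\subsection{A necessary and sufficient condition.}

Let
\[
h(r)=\int\big(1\wedge|z|^2r^{-2}\big)\,\nu(dz)=2\int_r^\infty\Theta(v)\,\frac{dv}{v}.
\]
For additive noise the next statement is due to Kulik (\cite{kulik} Theorem 1.4).

\begin{Pro}\label{count}
Assume {\rm(R$_u$)}. If $X_t$ has a bounded density for every $t>0$, then $h(r)/\log(1/r)\to\infty$ as $r\to0$.
\end{Pro}
\begin{proof}
Suppose that $h(r)\le M\log(1/r)$ along a sequence $r\to0$. With probability at least $r^{Mt}$, no mark exceeds $r$ before time $t$. Conditionally on this event, $X$ has drift $b_r=b-\int_{|z|>r}c(\cdot,z)\nu(dz)$, and the supremum of its martingale part has $L^2$ norm $O(r\sqrt{h(r)})$. By the Cauchy-Schwarz inequality, the Lipschitz constant of $b_r$ is $O(1+\sqrt{h(r)})=o(\log(1/r))$. Let $y_r$ solve $y_r'=b_r(y_r)$, $y_r(0)=x$. Gronwall's lemma gives
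\[
\bbP\big(|X_t-y_r(t)|\le r^{1/2}\big)\ge\tfrac12r^{Mt}
\]
for small $r$ in the sequence. This excludes a bounded density when $Mt<d/2$.
\end{proof}

\begin{Cor}\label{iff}
Assume {\rm(R$_u$)}, and {\rm(B$_u$)} for $V_1,\dots,V_m$. Suppose that the $Z^i$ have the same truncated variance $\Theta_1$, and that $\Theta_1(2^{-s})$ is within constant factors of a non-decreasing sequence. Then $X_t$ has a $C^\infty_b$ density for every $t>0$ if and only if $\Theta_1(2^{-s})\to\infty$.
\end{Cor}
\begin{proof}
Sufficiency is Theorem \ref{smooth}. If $\Theta_1(2^{-s})$ does not tend to infinity, then $\Theta_1$ is bounded, $h(r)=O(\log(1/r))$, and Proposition \ref{count} applies.
\end{proof}

\noindent{\it Example 1.} Take the L\'evy measure $\sum m_s\delta_{2^{-s}}$ with $m_s$ non-decreasing. The condition of Corollary \ref{iff} is $m_s\to\infty$. For the noise itself,
\[
\big|\E\exp(2\pi i\,2^sZ^1_t)\big|\ge\exp\big(-2\pi^2t\,\Theta_1(2^{-s})\big),
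\]
so its characteristic function decreases rapidly only if $\Theta_1(2^{-s})/s\to\infty$, which is Kallenberg's condition. The brackets gain exactly one logarithm. If $m_s=1$, then $Z^1_t$ has no density at any time. Theorem \ref{smooth} shows nevertheless that $X_t$ has a $C^k_b$ density for $t>(2k+d)/\kappa$, and hence that every invariant probability measure has a $C_b^\infty$ density.

\subsection{A single scalar noise.}

Consider $dX_t=W(X_{t-})\,dZ_t$ on the line, under (R). Suppose that $\nu(2^{-s-1}<|z|\le2^{-s})$ tends to infinity along a set of positive lower density. The fields $V_1=W$ and $V_2=W^2W''$ are admissible, by (a) and (c). With $g=WW''$ we have $V_2=gV_1$, and bracketing $k$ times with $V_1$ gives $\big((W\partial_x)^kg\big)W$. Theorem \ref{local} yields:

{\it If $W(x)\ne0$ and some derivative of positive order of $WW''$ does not vanish at $x$, then $X_t$ has a density for every $t>0$.}

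\medskip
\noindent{\it Example 2.} Let $W(x)=1+\frac12\sin x$. Then $WW''$ is analytic, periodic and non-constant, so (B$_u$) holds. The solution of $dX_t=(1+\frac12\sin X_{t-})\,dZ_t$ therefore has a $C^\infty_b$ density for all $t>0$. This applies in particular to the singular subordinator of the next section.

\subsection{Necessity of the bracket condition.}

For an integer $q\ge2m+2$ let
\[
\nu_*=\sum_{k\ge1}\ \sum_{q^k\le s\le2q^k}s\,\delta_{2^{-s}} .
\]
This measure has index zero and satisfies (\ref{A}). Let $Z^1,\dots,Z^m$ be independent driftless subordinators with L\'evy measure $\nu_*$, and fix $t$. The jumps of $Z^i$ smaller than $2^{-2q^k}$ have a sum of mean $O(q^{k+1}2^{-q^{k+1}})$. By the Borel-Cantelli lemma, a.s. for all large $k$, the variable $Z^i_t$ is within $2^{-(q-1)q^k}$ of $2^{-2q^k}\Z\cap[0,k]$. So $Z_t^i$ is carried by a set of Hausdorff dimension at most $2/(q-1)$.

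Moreover, for any real $a_0,\dots,a_m$, the variable $a_0t+\sum a_iZ^i_t$ lies a.s. for all large $k$ in a deterministic set of measure $O(k^m2^{(2m+1-q)q^k})$. This tends to zero, so {\it this variable is carried by a Lebesgue null set}.

\begin{Th}\label{necessity}
Let $V_0,\dots,V_m$ be real analytic Lipschitz vector fields on $\R^d$. Let $X$ solve the canonical equation with drift $V_0$ and jumps $\exp(\Delta Z^iV_i)$, started at $x$, where the $Z^i$ are independent driftless subordinators of index zero with jumps at most $1$. The following assertions are equivalent.
\begin{enumerate}
\item[(i)] The brackets of length at least two of $V_0,\dots,V_m$ span $\R^d$ at $x$.
\item[(ii)] $X_t$ has a density for all $t>0$ whenever all the $Z^i$ satisfy {\rm(\ref{A})}.
\end{enumerate}
If (i) fails and $\nu_i=\nu_*$ for all $i$, then the law of $X_t$ is singular for every $t$.
\end{Th}
\begin{proof}
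That (i) implies (ii) is Theorem \ref{local}, since $b_0=V_0$. Suppose that (i) fails. Let $\xi_0\ne0$ be orthogonal to the values at $x$ of all brackets of length at least two, and put $a_i=\langle\xi_0,V_i(x)\rangle$. Consider the fields $\tilde V_i=(V_i,a_i)$ on $\R^{d+1}$. Their brackets of length at least two have the form $(W,0)$, with $W$ a bracket of the same length. So the Lie algebra which they generate, evaluated at $(x,0)$, is contained in the graph of $\langle\xi_0,\cdot\rangle$.

By Nagano's theorem \cite{nagano}, $\R^{d+1}$ is partitioned into connected immersed submanifolds whose tangent spaces are the values of this analytic Lie algebra. The leaf $O$ through $(x,0)$ has dimension at most $d$.

The process $(X_t,J_t)$, with $J_t=a_0t+\sum a_iZ_t^i$, stays in $O$. Indeed, when each jump is filled in by the corresponding integral curve, its path becomes a solution of an ordinary equation $y'=\sum_{i=0}^m\alpha_i\tilde V_i(y)$ with bounded measurable controls $\alpha_i$. This equation can be solved locally within any leaf, forwards and backwards. By uniqueness, the set of times spent in each leaf is open, and connectedness gives the claim.

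If $\dim O<d$, the projection of $O$ on $\R^d$ is null. If $\dim O=d$, its tangent space at $(x,0)$ is the whole graph, so some $a_i$ is not zero. The last coordinate is then a submersion on $O$. As $J_t$ is carried by a null set, $(X_t,J_t)$ is carried by a null subset of the $d$-dimensional manifold $O$, whose projection on $\R^d$ is again null.
\end{proof}

\subsection{Counting the jumps is not enough.}

Condition (\ref{A}) cannot be replaced in Theorem \ref{local} by the condition of Proposition \ref{count}.

\begin{Pro}\label{lamp}
There is a L\'evy measure $\nu_0$, with $\nu_0(|z|>r)\ge(\log1/r)^{10/9}$ for small $r$, such that the process {\rm(\ref{gou})} driven by two independent pure jump processes with L\'evy measure $\nu_0$ has a singular law at all times.
\end{Pro}
\begin{proof}
Let $j_1$ be a large integer, $r_k=2^{-j_k}$, $n_k=r_k^{-1/2}$ and $j_{k+1}=\lceil n_k^{0.9}\rceil$. The measure $\nu_0=\sum n_k(\delta_{r_k}+\delta_{-r_k})$ has the announced tail and a finite first moment. Fix $t$. By the Markov and Doob inequalities and the Borel-Cantelli lemma, the following hold on $[0,t]$, a.s. for all large $k$:
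\begin{itemize}
\item the total variations of $Z^1$ and $Z^2$ are at most $k$, and the jumps smaller than $r_k$ contribute at most $r_{k+1}^{1/4}$ to them;
\item there are at most $n_{k-1}^2=(\log n_k)^{O(1)}$ jumps larger than $r_k$;
\item the running sum of the jumps $\pm r_k$ of $Z^1$ stays within $n_k^{0.6}r_k$ of zero.
\end{itemize}
Delete the jumps smaller than $r_k$. This changes $X_t$ by at most $Cke^{2k}r_{k+1}^{1/4}\le2^{-n_k^{0.9}/5}$. The process $Z^1$ then takes at most $n_k^{0.7}$ values, so $X_t$ becomes
\[
e^{a_0}\Big(x+\sum_{1\le j\le n_k^{0.7}}e^{-a_j}w_j\Big),\qquad a_j,w_j\in r_k\Z\cap[-k,k].
\]
There are at most $2^{n_k^{0.8}}$ such numbers. Hence $X_t$ lies a.s. for all large $k$ in a deterministic set whose measure tends to zero.
\end{proof}

\section{Comments.}

Hypothesis (B) is stronger than H\"ormander's condition, because the fields $V_i$ themselves are not counted. Our theorems therefore complement those of \cite{bd} \cite{picard} \cite{hpz} and do not contain them. Theorem \ref{necessity} shows that this price has to be paid for a singular noise. For instance a planar L\'evy process together with its L\'evy area, as studied in \cite{bd}, does not satisfy (B), and can only have a density if the L\'evy process has one.

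Smoothness of the coefficients is used in an essential way. The commutators of Proposition \ref{gap} have length at least of order $1/\delta$, and each level consumes derivatives. We do not know what remains true for the Lipschitz coefficients which the Dirichlet forms method allows.

An arbitrary smooth drift may be present, but we can use it in the brackets only when $\nu$ has index zero. The reason is Lemma \ref{energy}(iii), which controls the transport operator $Y$ when the jump part has small order.

Finally, Corollary \ref{iff} gives the exact condition on the noise only when the truncated variance is monotone. For very lacunary measures, Section 3.1 shows that a tail $r^{-\alpha}$ always produces a density, and Proposition \ref{lamp} that a tail $(\log1/r)^{10/9}$ may fail to. Whether a higher power of the logarithm always suffices is left open.

\end{document}
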